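\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{lemma}{Lemma}[subsection]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newcommand{\mf}{\mathfrak}
\newcommand{\mc}{\mathcal}
\newcommand{\mb}{\mathbb}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Ver}{\mathrm{Ver}}

\title[The Verschiebung in every characteristic]{The generic degree of the generalized Verschiebung for simple groups in every characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We determine the generic degree of Frobenius pull-back on the moduli of $G$-bundles for every simple simply connected group $G$, every curve of genus at least two, and every characteristic, including the bad and torsion primes. The answer is a Verlinde-type sum, unless $G$ has a special isogeny. In that case it is a product of two such sums.
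\end{abstract}
\maketitle
\tableofcontents

\section*{Introduction}

Let $X$ be a smooth projective curve of genus $g>1$ over an algebraically closed field $k$ of characteristic $p>0$, and let $G$ be a simple simply connected group over $k$. Pull-back along the relative Frobenius $F:X\to X^{(1)}$ defines the generalized Verschiebung
\[
\Ver^G_{X/k}:\Bun_G(X^{(1)})\longrightarrow \Bun_G(X).
\]

Its generic degree has been studied for $G=\mathrm{SL}_2$ and odd $p$. For a general curve of genus two it is $(p^3+2p)/3$ (cf.\ \cite{Os}, \cite{LP}). For $p+1>g$, Hoshi and Wakabayashi \cite{HW} proved
\begin{equation}\label{HW}
\deg(\Ver^{\mathrm{SL}_2}_{X/k})\le p^{g-1}\sum_{j=1}^{2p-1}\sin^{2-2g}\Big(\frac{\pi j}{2p}\Big).
\end{equation}
Kondo and Wakabayashi \cite{KW} then expressed the degree through edge numberings of graphs, and Zhang \cite{Zh} deduced a closed formula. Both results concern general curves (cf.\ \cite[Remark 6.1]{PP}).

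The present paper computes the degree with no restriction on $G$, $X$ or $p$. Let $\Lambda$ be the coroot lattice and $W_a=\Lambda\rtimes W$ the affine Weyl group, with simple reflections $s_0,\dots,s_r$. Let $\alpha_1,\dots,\alpha_r$ be the simple roots and $-\alpha_0$ the highest root. The prime $p$ is \emph{special} if $(G,p)$ is of type $(B_n,2)$ or $(C_n,2)$ with $n\ge2$, $(F_4,2)$, or $(G_2,3)$. Put
\[
\Xi=\begin{cases}\Lambda/p\Lambda& \text{if $p$ is not special},\\
\Lambda/\big(p\Lambda+\sum_{\alpha\text{ short}}\mb Z\alpha^\vee\big)&\text{if $p$ is special}.\end{cases}
\]
The group $W_a$ acts on $\Xi$ by affine transformations. It acts on the right on the $\mb Q$-vector space $M$ with orthonormal basis $[\lambda]$, $\lambda\in\Xi$, by
\begin{equation}\label{M}
[\lambda]s_i=[s_i\lambda]\ \text{ if } s_i\lambda\ne\lambda,\qquad [\lambda]s_i=-[\lambda]\ \text{ if } s_i\lambda=\lambda .
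\end{equation}
Let $W_a$ act on weights through $W$. For each weight $\varpi$, define an operator on $\mb Q[W_a]$ by
\begin{equation}\label{D}
D_\varpi(1)=0,\qquad D_\varpi(s_iw)=s_iD_{s_i\varpi}(w)+\langle\varpi,\alpha_i^\vee\rangle w ,
\end{equation}
and put $\mc P=\bigcap_\varpi\ker D_\varpi$. We shall see that $\mc P$ acts on $M\otimes\mb C$ by commuting normal operators with simple joint spectrum. These operators are spanned by the explicit elements of Lemma \ref{chi}. Set
\[
Z_g(G,p)=\sum_v|v(0)|^{2-2g},
\]
where $v=\sum v(\lambda)[\lambda]$ runs through an orthonormal joint eigenbasis.

\begin{thmA}[= Theorem \ref{main}]
For every $G$, $p$ and $X$ as above,
\[
\deg(\Ver^G_{X/k})=\begin{cases}Z_g(G,p)&\text{if $p$ is not special},\\ Z_g(G,p)\cdot Z_g(G^*,p)&\text{if $p$ is special},\end{cases}
\]
where $G^*$ is the simply connected group with the dual root system.
\end{thmA}

For $\mathrm{SL}_2$ this replaces \eqref{HW} by Zhang's formula, now for all curves and all primes. In genus two the degree is $48$ for $(G_2,2)$, $27^2$ for $(G_2,3)$ and $400^2$ for $(F_4,2)$. The case distinction is necessary: for $(\mathrm{Sp}_4,2)$ and $g=2$ the degree is $16$, whereas the sum formed from $\Lambda/2\Lambda$ is $24$.

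The main difficulty lies in bad characteristic. We compactify the space of connections with zero $p$-curvature by nilpotent Higgs fields, and we need a bound on the dimension of the boundary. In very good characteristic, the Beilinson--Drinfeld estimate for the global nilpotent cone provides one (cf.\ \cite[\S2.10]{BD}, \cite[Appendix D]{AG}). At bad primes their argument breaks down, because centralizers are not smooth and the parabolic subgroup attached to a Higgs field may exist only over an inseparable extension. In \S2 we show that limits of our connections satisfy a first-order differential condition, and that this condition restores the estimate.

Several other ingredients have precedents. Very stable bundles are used for this problem in \cite{KW}. Degeneration of dormant connections to nodal curves goes back to \cite{Mo} (cf.\ also \cite{Wa}). The operators $T_i$ of \S3.2 are those of \cite{Lu} and \cite{AM}. The space $\mc P$ is an analogue of Peterson's subalgebra of the affine nil-Hecke ring, and fusion rings of this shape were constructed for $\mf{sl}_3$ and $\mf{sl}_4$ in conformal field theory (cf.\ \cite{FGP}, \cite{FP}).

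\subsection*{Notation and Conventions}
Fix a maximal torus and a Borel subgroup $T\subset B\subset G$, with Lie algebras $\mf t\subset\mf b\subset\mf g$, and Chevalley root vectors $e_\alpha$. In simply laced types all roots are long. For $\lambda\in\Xi$, write $\lambda^*=-w_0\lambda$. An element $x$ of a restricted Lie algebra is \emph{toral} if $x^{[p]}=x$. We often use that the differential of the $p$-th power map at $x$ is $(\ad x)^{p-1}$.

\section{The generalized Verschiebung and dormant connections}

\subsection{}
The stack $\Bun_G(X)$ is smooth and irreducible. The \emph{degree} of a representable morphism to such a stack is the length of its geometric generic fiber. For $\mathrm{SL}_2$ this agrees with the degree in \cite{HW}, since pull-back is the identity on the automorphism group $\mu_2$ of a stable bundle. By Cartier descent, the fiber of $\Ver^G_{X/k}$ over $E$ is the scheme of connections on $E$ that are \emph{dormant}, i.e., have zero $p$-curvature.

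If $p$ is special, there are special isogenies $\tau:G\to G^*$ and $\tau^*:G^*\to G$ whose composites are the Frobenius maps. The ideal $\mf n=\ker d\tau=\operatorname{im}d\tau^*$ is spanned by the $e_\alpha$ and $\alpha^\vee$ with $\alpha$ short. If $p$ is not special, put $\mf n=0$. A bar denotes reduction modulo $\mf n$. The set of toral elements of $\bar{\mf t}$ is $\Xi$. Every toral element of $\bar{\mf g}$ (resp., $\bar{\mf b}$) is conjugate under $G$ (resp., $B$) to one of these.

\subsection{}
Let $X$ be an irreducible, at worst nodal, projective curve of any genus, with dualizing sheaf $\omega$ and distinct smooth marked points $x_1,\dots,x_n$. Put $D=\sum x_j$. Let $\mf B$ be the stack of $G$-bundles $E$ with a flag, i.e., a $B$-reduction, at each $x_j$. Let $\mf a\subset\mf g_E$ be the sheaf of sections preserving the flags. Then $d:=\dim\mf B=-\chi(\mf a)$.

Until \S4.3, \emph{all connections have values in $\bar{\mf g}$}. Thus, for a scalar $\epsilon$, an $\epsilon$-connection is locally $\epsilon\,\mathrm d+A$ with $A\in\bar{\mf a}\otimes\omega(D)$, subject to the usual gauge rule. It is a connection if $\epsilon=1$ and a Higgs field if $\epsilon=0$. The $p$-curvature makes sense because $\mf n$ is a $G$-stable restricted ideal.

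The $\epsilon$-connections on $E$, for varying $\epsilon$, are the global sections of an extension of $\mc O_X$ by $\bar{\mf a}\otimes\omega(D)$. They therefore form a linear scheme $\mc C\to\mf B$. Connections form the open part $\epsilon\neq0$ of its projectivization $\mb P\mc C$, and this part is affine over $\mf B$.

The residue of a dormant connection at $x_j$ is toral. Its image $\lambda_j\in\Xi$ in $\bar{\mf t}$ is called the \emph{exponent}, and is locally constant in families. For $\lambda\in\Xi^n$, let $\mf D_\lambda$ be the stack of dormant connections with exponents $\lambda$, and $\overline{\mf D}_\lambda$ its closure in $\mb P\mc C$.

\begin{lemma}\label{smooth}
\textup{(i)} In a vector bundle of restricted Lie algebras, the scheme of toral elements is smooth over the base, with relative tangent space $\operatorname{im}(\ad x)$ at $x$.

\textup{(ii)} Consider a family of curves as above over a smooth irreducible base, with smooth generic fiber. Then $\mf D_\lambda$ is smooth over the base, of relative dimension $d$. If logarithmic poles are also allowed at further smooth points without flags, smoothness persists, and each such point adds $\frac12\operatorname{rank}(\ad\mathrm{Res})$ to the dimension.
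\end{lemma}

\begin{proof}
(i) Let $\tilde x$ lift a toral element across a square-zero ideal. Then $\tilde x^{[p]}-\tilde x$ commutes with $\tilde x$ and has zero $p$-th power, so $\tilde x^{[p]}$ is a toral lift. Two toral lifts differ by an element of $\ker((\ad x)^{p-1}-1)=\operatorname{im}(\ad x)$.

(ii) \'Etale locally, the logarithmic tangent sheaf has a generator $\partial$ with $\partial^p=\partial$. A connection is dormant exactly when $\nabla_\partial$ is toral. By the argument for (i), lifts across a small extension exist locally and are locally gauge equivalent. They form a gerbe banded by the sheaf $\mc H$ of sections of $\mf a$ with horizontal image in $\bar{\mf a}$. This sheaf is coherent on $X^{(1)}$, so $H^2(\mc H)=0$. The stack is therefore smooth of relative dimension $-\chi(\mc H)$.

This number is locally constant, so we may compute it on a smooth curve. The colength of $F^*(\bar{\mf a}^\nabla)\subset\bar{\mf a}$ at a pole is the sum of the least nonnegative residues of the negatives of the eigenvalues of $\nabla_{t\partial_t}$ on the fiber of $\bar{\mf a}$. At a flagged point, a pair of roots $\pm\alpha$ of $\bar{\mf g}$ has eigenvalues $a,1-a$ and contributes $p-1$. It also lowers $\deg\bar{\mf a}$ by one. At an unflagged point the eigenvalues are $a,-a$, and the pair contributes $p$ if $a\ne0$. Hence
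\[
\deg\bar{\mf a}^\nabla=\deg\bar{\mf a}-\tfrac12\textstyle\sum\operatorname{rank}(\ad\mathrm{Res}),
\]
summed over the unflagged points. Adding the kernel of $\mf a\to\bar{\mf a}$ gives the assertion.
\end{proof}

\section{Relationship with nilpotent orbits}

\subsection{}\label{form}
We first embed $\bar{\mf g}$ in a Lie algebra with a nondegenerate form. Let $\beta$ be the $W$-invariant form on $\Lambda_{\mb Q}$ with $q_\alpha:=\beta(\alpha^\vee,\alpha^\vee)/2=1$ for long $\alpha$. Put $\hat G=(G\times T)/Z(G)$. Its cocharacter lattice consists of the pairs of coweights $(a,b)$ with $a-b\in\Lambda$. On this lattice, $\beta(a,a')-\beta(b,b')$ has Gram matrix
\[
\begin{pmatrix}\beta&Q\\Q&0\end{pmatrix},\qquad Q=\operatorname{diag}(q_{\alpha_1},\dots,q_{\alpha_r}),
\]
in the basis $(\alpha_i^\vee,0)$, $(\varpi_i^\vee,\varpi_i^\vee)$. Together with $(e_\alpha,e_{-\alpha})=q_\alpha$, it defines an invariant symmetric form on $\hat{\mf g}=\Lie\hat G$ over $\mb Z$.

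Over $k$, the radical $\mf r$ is zero unless $p$ is special. In that case it is spanned by the short root vectors and the above basis vectors with $\alpha_i$ short. Thus $\mf r$ is a restricted ideal with $\mf r\cap\mf g=\mf n$. The algebra $\mf l=\hat{\mf g}/\mf r$ contains $\bar{\mf g}$ and has a nondegenerate $\hat G$-invariant form $(\ ,\ )$.

A cocharacter $\gamma$ defines gradings $\hat{\mf g}(i)$, $\mf l(i)$ and a parabolic subgroup $P$ with Lie algebra $\hat{\mf g}(\ge0)$. Call $\gamma$ a \emph{Dynkin cocharacter} if it is conjugate to one given by an $\mf{sl}_2$-triple in characteristic zero. Its \emph{height} is the largest degree occurring in $\hat{\mf g}$. We use the following results.

\begin{itemize}
\item[(F1)] A nonzero unstable vector $e$ has optimal cocharacters. They all define the same $P$, every maximal torus of $P$ contains one, and $P(k)$ contains the stabilizer of the line $ke$ \cite{Ke}.
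\item[(F2)] In any characteristic, a nonzero nilpotent $e\in\hat{\mf g}$ has an optimal Dynkin cocharacter with $e\in\hat{\mf g}(\ge2)$. The component of $e$ in $\hat{\mf g}(2)$ is nonzero and has the same optimal cocharacter \cite{CP}.
\item[(F3)] In characteristic zero, a nilpotent orbit of height at most $3$ contains a sum of root vectors for pairwise orthogonal simple roots \cite{Pa}. The orbits of height $\equiv1\bmod4$ are $\tilde A_2+A_1$ in $F_4$, $2A_2+A_1$ in $E_6,E_7,E_8$ and $2A_2+2A_1$ in $E_8$, all of height $5$, and $A_4+A_3$ in $E_8$, of height $9$ \cite{Pa}, \cite{EKV}.
\item[(F4)] Every $G$-torsor over the function field of a surface over $k$ is trivial \cite{dJHS}.
\end{itemize}

For a nonempty set $J$ of simple roots whose root vectors are nonzero in $\mf l$, put $e_J=\sum_{\alpha\in J}e_\alpha$. Let $\gamma_J$ be the sum of the positive coroots of the subsystem generated by $J$, and let $T_J\subset\hat G$ be the connected center of the corresponding Levi subgroup. The torus $T_J\gamma_J(\mb G_m)$ stabilizes $ke_J$, and its centralizer is the maximal torus. By (F1), that maximal torus contains an optimal cocharacter. Since $\gamma_J$ is the shortest vector on which all $\alpha\in J$ are at least $2$, \emph{$\gamma_J$ is optimal for $e_J$}.

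\subsection{}
Let $0\neq e\in\mf l$ satisfy $e^{[p]}=0$. Let $C\subset\hat G$ be its scheme-theoretic stabilizer, $\mf c=\Lie C$, and $O=\hat G/C$ its orbit. The failure of smoothness of $C$ is measured by
\[
Y:=T_eO/[e,\mf l]\ \subset\ H:=\ker(\ad e)^{p-1}/[e,\mf l].
\]
The space $H$ carries the pairing $\langle y,y'\rangle=((\ad e)^{p-2}y,y')$.

For $c\in\mf c$, the truncated exponential $\sum_{i<p}s^ic^i/i!$ is a point of $C(k[s]/s^p)$. Any lift to $\hat G(k[s]/s^{p+1})$ sends $e$ to $e+s^py$ for some $y\in T_eO$. The class $y(c)\in Y$ does not depend on the lift.

By the structure theorem for formal groups over a perfect field \cite[Exp.\ VII$_B$, \S5]{SGA}, there are formal coordinates $z_i$ at $1\in\hat G$ in which the ideal $I$ of $C$ is generated by powers $z_i^{p^{a_i}}$ of some of them. Let $\mf m$ be the maximal ideal. Since $\hat G\to O$ is flat, $T_e^*O=I/\mf mI$. So the $z_i^{p^{a_i}}$ with $a_i\ge1$ form a basis of $Y^*$, while the corresponding $dz_i$ form a basis of $(\mf c/\Lie C_{\rm red})^*$. For each $a$, the span of the $dz_i$ with $a_i\le a$ is determined by the initial ideal of $I$, so it is stable under any torus normalizing $C$. We obtain:

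\begin{itemize}
\item[(a)] If a torus acts on $ke$ by the character $\kappa$, its weights on $Y$ are $\kappa+p^{a_i}\kappa_i$, where the $\kappa_i$ are its weights on $\mf c/\Lie C_{\rm red}$.
\item[(b)] If $a_i=1$, then $z_i^p$ takes the value $dz_i(c)^p$ on $y(c)$.
\end{itemize}
Moreover, if $e\in\mf l(2)$, taking the last nonzero iterate under $\ad e$ shows:
\begin{itemize}
\item[(c)] If $H(m)\ne0$, then $\mf c$ is nonzero in some degree at most $m+2p-4$.
\end{itemize}

\begin{prop}\label{orbit}
The element $e$ has an optimal Dynkin cocharacter $\gamma$ with $e\in\mf l(2)$, such that the following assertions hold.
\begin{itemize}
\item[(i)] $\mf r(i)=0$ for $|i|\ge2$. The map $\ad e:\mf l(i)\to\mf l(i+2)$ is injective for $i\le-2$ and surjective for $i\ge0$.
\item[(ii)] Frobenius maps $C$ into $P^{(1)}$. The space $Y$ is spanned by classes $y(c)$ for which the image of $c$ in $\mf l$ lies in $(\ad e)^{p-1}\mf l$.
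\item[(iii)] The pairing $\langle\ ,\ \rangle$ is nondegenerate on $Y$.
\end{itemize}
\end{prop}

\begin{proof}
(i) The injectivity and surjectivity statements are dual to each other. Suppose first that $p$ is not special, and choose $\gamma$ by (F2). The component $e_2\in\mf l(2)$ of $e$ has zero $p$-th power, so (i) holds for $e_2$ by Lemma \ref{minus2} below. Then both $e_2$ and $e$ have open $P$-orbit in $\mf l(\ge2)$, so they are conjugate.

In particular, $O$ is determined by $\gamma$. Also $\mf l(i)=0$ for $i\ge2p$, because $(\ad e)^p=0$. If $\gamma=\gamma_J$, then $e_J^{[p]}\in\mf l(2p)=0$, and so $e$ is conjugate to $e_J$. For $p=2$, (F3) now allows us to take $e=e_J$ with $J$ pairwise orthogonal.

Next let $p$ be special. The Lie algebra of the subgroup generated by the maximal torus and the long root groups maps onto $\mf l$, with kernel a central torus. So $e$ lifts to an element with zero $p$-th power there. By the previous paragraph, we may assume that $e$ is a sum of root vectors for pairwise orthogonal long roots, or, for $G_2$, for at most two simple roots of the long $A_2$.

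Suppose two of these roots satisfy $\beta_1-\beta_2=p\delta$ for a root $\delta$. The root group of $\delta$ sends $e_{\beta_2}$ to $e_{\beta_2}\pm s^pe_{\beta_1}$ in $\mf l$ and fixes the other summands, so we can remove $e_{\beta_1}$. After repeating this, a single root remains, except in type $B_n$, where we reach a conjugate of
\[
J=\{\varepsilon_1-\varepsilon_2,\ \varepsilon_3-\varepsilon_4,\ \dots,\ \varepsilon_{2m-1}-\varepsilon_{2m}\}.
\]
In every case $e=e_J$ up to conjugacy, $\gamma_J$ has height $2$, and short roots have degree $0$ or $\pm1$. The map $\mf l(0)\to\mf l(2)$ is onto: for one root the torus suffices, and in type $B_n$ it contains the action of $\mf{gl}_{2m}$ on a nondegenerate element of $\wedge^2k^{2m}$.

(ii) By (i), $C\cap P$ is smooth. Hence $C_{\rm red}=C\cap P$ by (F1), and $\mf c/\Lie C_{\rm red}=\mf c(-1)$. By (a) and (c), each $a_i\geq1$ satisfies $2p-2-p^{a_i}\ge-1$, so $a_i=1$. Therefore Frobenius maps $C$ into $C_{\rm red}^{(1)}$. By (b), $Y$ is spanned by the $y(c)$ with $c\in\mf c(-1)$. It lies in degree $2-p$ and has the same dimension as $\mf c(-1)$.

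Lift $e$ to $\tilde e\in\hat{\mf g}(2)$ over the Witt vectors. In characteristic zero $\tilde e$ lies in the open orbit, so $d\gamma(1)=[\tilde e,\tilde f]$ for some $\tilde f$ of degree $-2$. The injectivity in (i) forces $\tilde f$ to be integral. Let $f$ be its reduction. For $c\in\mf l(-1)$ with $[e,c]=0$, the $\mf{sl}_2$-relations give
\[
(\ad e)^{p-1}(\ad f)^{p-1}c=\pm((p-1)!)^2c=\pm c .
\]
Thus $\mf c(-1)/\mf r(-1)=(\ad e)^{p-1}\mf l(1-2p)\cong\mf l(1-2p)$, which proves (ii).

(iii) \emph{The case $p=2$.} We have $e=e_J$ with $J$ pairwise orthogonal. By (a), the $T_J$-weights of $Y$ are the restrictions of $2\delta$, where $\delta$ is a root of $\mf l(-3)$ or of $\mf r(-1)$. Put
\[
\delta_*=2\delta-\sum_{\alpha\in J}\langle\delta,\alpha^\vee\rangle\alpha .
\]
This vector is orthogonal to $J$, and it is a long root. Indeed, in simply laced types exactly three of the pairings are $-1$ and the others vanish, so $\delta_*$ has the length of a root. For $G_2$ we have $\delta_*=2\delta+3\alpha$ with $\alpha$ short. For special $p$ we have $\delta_*=2\delta+\alpha=s_\delta\alpha$.

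By length, no other root has the same restriction to $T_J$ as $\delta_*$. So $Y$ is spanned by the classes of the $e_{\delta_*}$. The map $-\prod_{\alpha\in J}s_\alpha$ permutes the roots $\delta$ and negates $\delta_*$. Since $(e_{\delta_*},e_{-\delta_*})=1$, the pairing is nondegenerate.

\emph{The case $p>2$.} Assume $Y\ne0$. We claim that exactly $\dim Y$ Jordan blocks of $\ad e$ on the odd part of $\mf l$ have size less than $p$, and that they all run from degree $2-p$ to degree $p-2$. Granting this, $Y=H(2-p)$. The map $(\ad e)^{p-2}$ then identifies $Y$ with the degree $p-2$ part of $\ker(\ad e)/(\ad e)^{p-1}\mf l$, which is dual to $H(2-p)$. This gives (iii).

For $(G_2,3)$ the claim holds because $\mf l(-1)$ and $\mf r(-1)$ both have dimension $2$. Otherwise $\gamma$ has height $2p-1$, so $e=e_J$ is in the list of (F3). Embed $J$ in a subsystem of type $\tilde A_2+A_2$ for $F_4$, $3A_2$ for $E_6$ and $E_7$, and $4A_2$ or $2A_4$ for $E_8$. Then $e$ is regular in the first factor, and also in the second for $(E_n,3)$. It has Jordan type $(p-1,1)$ in $m$ further factors, where $m=2$ for $2A_2+2A_1$ and $m=1$ otherwise.

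Write $V$ for a standard module of a factor, or its dual. The roots outside the subsystem span the following modules:
\begin{itemize}
\item for $F_4$, two modules $\mathrm{Sym}^2V\otimes V$;
\item for $(E_n,3)$, tensor products of modules $V$, each involving one of the first two factors;
\item for $(E_8,5)$, two modules $V\otimes\wedge^2V$ and two modules $\wedge^2V\otimes V$.
\end{itemize}
Each has a tensor factor that is free over $k[e]/(e^p)$, so each is free. The non-free blocks of odd degree therefore come from the $m$ factors of Jordan type $(p-1,1)$. Each such factor gives two blocks of the required form.

Finally, degree $2p-1$ occurs only at the top of the modules $\mathrm{Sym}^2V\otimes V$ (as $4+1$), $V\otimes V\otimes V$ (as $2+2+1$), or $\wedge^2V\otimes V$ (as $6+3$), and there are $2m$ of these. So $\dim Y=\dim\mf l(2p-1)=2m$.
\end{proof}

It remains to prove the lemma used in part (i).

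\begin{lemma}\label{minus2}
Suppose that $p$ is not special, $\gamma$ is optimal for $e\in\hat{\mf g}(2)$, and $e^{[p]}=0$. Then $\mf c(i)=0$ for $i\le-2$.
\end{lemma}

\begin{proof}
Suppose the lowest degree of $\mf c$ is $-j\le-2$. By (F1), $\Lie C_{\rm red}$ has no negative degrees. So (a) and (c) give $-j\le2p-2-jp^a$ for every exponent $a=a_i$ attached to degree $-j$. Hence $j=2$ and $a=1$. By (b), $y(c)$ is a nonzero class of degree $2-2p$ for each nonzero $c\in\mf c(-2)$.

The kernel of $(\ad e)^{p-1}$ in degree $2-2p$ has dimension at least $\dim\hat{\mf g}(-2p)+\dim\mf c(-2)$. It injects into $\mf c(-2)$ under $(\ad e)^{p-2}$. Thus $\hat{\mf g}(-2p)=0$, and
\[
\psi(c)=(\ad e)^{p-2}y(c)
\]
is a well-defined self-map of $\mf c(-2)\setminus\{0\}$.

Fix such a $c$. It commutes with $e$ and $c^{[p]}=0$, so $(e,c)$ defines a homomorphism $\boldsymbol\alpha_p^2\to G$. We find a fixed flag by a going-down argument in the manner of \cite{RY}. The Frobenius $\mb A^2\to\mb A^2$ is an $\boldsymbol\alpha_p^2$-torsor. By (F4), the induced $G$-torsor is generically trivial. This gives an $\boldsymbol\alpha_p^2$-equivariant rational map $\mb P^2\dashrightarrow G/B$. It is defined at a general point of the line at infinity, which translations fix. So $\boldsymbol\alpha_p^2$ has a fixed point on $G/B$.

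The fixed locus is projective and $\gamma$-stable. Hence $e$ and $c$ lie in the nilradical $\mf u$ of a $\gamma$-stable Borel subalgebra. Filter $\mf u$ by root height, with pieces $\mf u_m=\Lie U_m$. If $c\in\mf u_m$, the lift defining $y(c)$ can be taken in $U_m$, and so $\psi(c)\in\mf u_{m+1}$. Some iterate $\psi^N(c)$ is therefore zero, a contradiction.
\end{proof}

\subsection{}
Let $K$ be the function field of a curve over an algebraically closed extension of $k$. Write $'=d/dt$ for a separating element $t$. Call $\varphi\in\mf l(K)$ \emph{quasi-constant} if
\[
\varphi^{[p]}=0\qquad\text{and}\qquad\varphi'\in[\varphi,\mf l(K)] .
\]
The condition is unchanged by finite separable extension of $K$ and by conjugation under $\hat G(K)$. It is also unchanged by scaling, since $\varphi\in[\varphi,\mf l(K)]$ by Proposition \ref{orbit}(i). So it makes sense for a Higgs field at the generic point of a curve.

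Let $\Sigma\subset\mf l\times\mf l$ be the fiber at $\epsilon=0$ of the closure of $\{(x,x^{[p]}/\epsilon,\epsilon):\epsilon\ne0\}$.

\begin{prop}\label{limit}
\textup{(i)} $\varphi$ is quasi-constant if and only if $(\varphi,(\ad\varphi)^{p-2}\varphi')\in\Sigma(K)$.

\textup{(ii)} If $\varphi\ne0$ is quasi-constant, its optimal parabolic is defined over $K$.

\textup{(iii)} In a family of irreducible nodal curves, a Higgs field is quasi-constant if its point in $\mb P\mc C$ is a specialization of a dormant connection or of a quasi-constant Higgs field.
\end{prop}

\begin{proof}
(i) If $\varphi'=[\varphi,u]$ and $\varphi^{[p]}=0$, take $x=\varphi+\epsilon u$.

For the converse, let $(e,\eta)$ be a geometric point of $\Sigma$ with $e\ne0$. Then $e^{[p]}=0$. Choose a discrete valuation ring $R$, a nonzero $\epsilon\in\mf m_R$, and $A\in\mf l(R)$ such that $(A,A^{[p]}/\epsilon)$ reduces to $(e,\eta)$. The invariant polynomial
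\[
\Psi(x)=(x,x^{[p]})\quad\text{satisfies}\quad d\Psi_x(u)=(x^{[p]},u).
\]
Let $c\in\mf c$ have image $(\ad e)^{p-1}u$. Lift it to $\tilde c\in\hat{\mf g}(R)$ with image $(\ad A)^{p-1}\tilde u$. Then $[A,\tilde c]=[A^{[p]},\tilde u]$ is divisible by $\epsilon$. Hence a lift $h\in\hat G(R[s]/s^{p+1})$ of the truncated exponential of $\tilde c$ satisfies
\[
hA=A+\epsilon s\,b(s)+s^py ,
\]
where $y$ reduces to a representative of $y(c)$. Expand $\Psi(hA)=\Psi(A)$ modulo $\epsilon^2$. The only surviving term is $s^p(A^{[p]},y)$, so $(A^{[p]},y)\in\epsilon^2R$. Therefore $(\eta,y(c))=0$.

Apply this to $e=\varphi$ and $\eta=(\ad\varphi)^{p-2}\varphi'$. By Proposition \ref{orbit}(i), the orbit $O$ is defined over $k$, so $\varphi'\in T_\varphi O$. By part (ii) of that proposition, the class of $\varphi'$ pairs to zero with all of $Y$. By part (iii), the class vanishes.

(ii) Proposition \ref{orbit}(ii) shows that Frobenius induces a morphism $O\to(\hat G/P)^{(1)}$. Its differential kills $[\varphi,\mf l]$. The image of $\varphi$ thus has zero derivative, so its coordinates lie in $K^p$. It is therefore the Frobenius image of a $K$-point of $\hat G/P$, and this point is the optimal parabolic.

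(iii) Realize the specialization over a discrete valuation ring, and work \'etale locally at the generic point of the special fiber. The second case follows from (i), as $\Sigma$ is closed. In the first case, $\varphi$ is the reduction of some $A$ with $(\epsilon\partial_t+A)^{[p]}=0$ and $\epsilon\neq0$. Jacobson's formula gives
\[
A^{[p]}\equiv\epsilon(\ad A)^{p-2}A'\pmod{\epsilon^2},
\]
so (i) applies again.
\end{proof}

\subsection{}
We can now adapt the dimension count of \cite[\S2.10]{BD}.

\begin{prop}\label{dim}
Let $X$ be smooth. An irreducible substack of the stack of Higgs fields on objects of $\mf B$ has dimension at most $d$ if its generic point is quasi-constant. In particular, the generic object of $\mf B$ has no nonzero quasi-constant Higgs field.
\end{prop}

\begin{proof}
The second assertion follows from the first by scaling. The isogeny $G\times T\to\hat G$ induces a map of moduli stacks with zero-dimensional fibers, and twisting by a $T$-bundle does not affect Higgs fields. So it suffices to prove the bound for $\hat G$. In this proof $\mf a$ denotes the sheaf attached to $\hat G$.

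Let $\varphi\ne0$ be quasi-constant. Its residues are nilpotent, so the form makes it a section of $\mf a^\vee\otimes\omega$. By Proposition \ref{limit}(ii) it defines a $P$-reduction at the generic point, and hence on all of $X$. Give $\mf a$ the induced filtration. By Proposition \ref{orbit}(i), $\varphi$ is a section of $(\mf a/\mf a^{\ge-1})^\vee\otimes\omega$ that lies generically in the open $P$-orbit of $\mf l(\ge2)$.

Fix $\gamma$ and the positions of the flags relative to $P$. There are finitely many choices. Let $\mf Y$ be the stack of such $P$-bundles, flags and sections. It maps representably to the stack of Higgs fields, and its deformation complex is
\[
\mf a^{\ge0}\longrightarrow(\mf a/\mf a^{\ge-1})^\vee\otimes\omega .
\]
The cokernel is torsion, so $\mb H^2=0$. Thus $\mf Y$ is smooth of dimension
\[
-\chi(\mf a^{\ge0})-\chi(\mf a/\mf a^{\ge-1})=-\chi(\mf a)+\chi(\mathrm{gr}^{-1}\mf a).
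\]

It remains to show $\chi(\mathrm{gr}^{-1}\mf a)\le0$. For $x\in\hat{\mf g}_{\mb Z}(-2)^*$, let $\Delta(x)$ be the determinant of the form $x([\ ,\ ])$ on $\hat{\mf g}_{\mb Z}(-1)$. This polynomial is nonzero because $\gamma$ is a Dynkin cocharacter. Dividing by its content gives a semi-invariant $\Delta_0$ of the Levi subgroup that is nonzero modulo $p$, and hence nowhere zero on the open orbit. So $\Delta_0(\varphi)$ is a nonzero rational section of
\[
(\det\mathrm{gr}^{-1}\mf a)^{-2}\otimes\omega^m,\qquad m=\operatorname{rank}\mathrm{gr}^{-1}\mf a .
\]
It is regular away from the marked points. At a marked point, choose a trivialization in which $P$ and the flag both contain the standard torus. Then $\mf a$ has a basis of root and torus vectors multiplied by powers of $t$, with structure constants in $\mb Z[t]$. In this basis each monomial of $\Delta$, and so of $\Delta_0$, acquires a nonnegative power of $t$. The section is therefore regular everywhere, and $\deg\mathrm{gr}^{-1}\mf a\le m(g-1)$.
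\end{proof}

\section{Degeneration and Hecke modifications}

\subsection{}
For smooth $X$, Propositions \ref{limit} and \ref{dim} show that the generic fiber of $\mf D_\lambda\to\mf B$ is both affine and projective. Denote its length by $N_g(\lambda_1,\dots,\lambda_n)$. The notation anticipates that it does not depend on the pointed curve.

\begin{prop}\label{fact}
\textup{(i)} $N_g(0,\lambda)=N_g(\lambda)=N_g(\lambda^*)$ for $\lambda\in\Xi^n$.

\textup{(ii)} $N_0(\lambda,\mu)=\delta_{\mu,\lambda^*}$ for $\lambda,\mu\in\Xi$.

\textup{(iii)} For $g\ge1$, the number $N_g(\lambda)$ is the same for all smooth pointed curves, and
\[
N_g(\lambda)=\sum_{\mu\in\Xi}N_{g-1}(\lambda,\mu,\mu^*).
\]
\end{prop}

\begin{proof}
(i) A residue with exponent $0$ is toral and nilpotent, hence zero, and the flag there is arbitrary. The stacks involved are reduced, so the first equality follows. For the second, apply the automorphism of $(G,B,T)$ inducing $-w_0$.

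(ii) The generic object is the trivial bundle on $\mb P^1$ with opposite flags at $0$ and $\infty$. Its connections are $\mathrm d+A\,dt/t$ with $A\in\bar{\mf t}$, and the dormant ones are those with $A\in\Xi$.

(iii) We use the following principle twice. Suppose a family of bundles has a smooth irreducible base, and its stack of dormant connections is smooth of the same dimension. Away from the image of the boundary, the projection is finite, and hence flat. By Proposition \ref{limit}(iii), \emph{all bundles in the family without nonzero quasi-constant Higgs fields have fibers of the same length}.

By (i), we may assume $n\ge1$. Take a smooth pointed curve $\tilde X$ of genus $g-1$ with two more points $x,y$. Let $\mf B^{\rm fr}$ classify bundles on $\tilde X$ with flags at the $x_j$ and trivialized fibers at $x,y$. The graphs of $\mathrm{Ad}(2\rho^\vee(u))$, $u\ne0$, extend to a bundle of restricted subalgebras $\mf d_u\subset\bar{\mf g}\times\bar{\mf g}$ over $\mb A^1$, with
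\[
\mf d_0=\bar{\mf b}\times_{\bar{\mf t}}\bar{\mf b}^- .
\]
Over $\mf B^{\rm fr}\times\mb A^1$, consider dormant connections with exponents $\lambda$ and with logarithmic poles at $x,y$ such that $(\mathrm{Res}_x,-\mathrm{Res}_y)\in\mf d_u$.

This stack is smooth of the required dimension. Indeed, without the condition on residues it is smooth by Lemma \ref{smooth}(ii). The residue map to pairs of toral elements is $G\times G$-equivariant, and hence smooth by Lemma \ref{smooth}(i). Our stack is its base change to the scheme of toral elements of $\mf d$. If $m$ is the common rank of $\ad\mathrm{Res}_x$ and $\ad\mathrm{Res}_y$, the dimension is $(\dim\mf B^{\rm fr}+m)-2m+(m+1)$.

At $u=0$, the generic bundle has no nonzero quasi-constant field by Proposition \ref{dim}. Its fiber has length $\sum_\mu N_{g-1}(\lambda,\mu,\mu^*)$. By Proposition \ref{limit}(iii), the generic point of $\mf B^{\rm fr}\times\mb A^1$ has no such field either. That point gives the generic bundle on the nodal curve $\tilde X/(x\sim y)$, with the same connections and Higgs fields.

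Now apply the principle to the relative stack $\mf B$ over the irreducible curves in $\overline{\mc M}_{g,n}$, using Lemma \ref{smooth}(ii). It compares this nodal fiber with the generic fiber on each smooth curve.
\end{proof}

\subsection{}
Let $X$ be smooth. Let $A(\mf B)$ be the rational Chow ring \cite{EG}, completed by degree and taken in the limit over quasi-compact open substacks. Let $\mathrm{ev}:A(\mf B)\to\mb Q$ be the degree zero term. With $q:\mb P\mc C\to\mf B$ and $\xi=c_1(\mc O(1))$, put
\[
\sigma_\lambda=q_*\big((1-\xi)^{-1}\cap[\overline{\mf D}_\lambda]\big),\qquad\text{so that }\ \mathrm{ev}(\sigma_\lambda)=N_g(\lambda).
\]

Fix a marked point. For $0\le i\le r$, replace the Iwahori subgroup $\mathbf I$ there by the minimal parahoric $\mathbf P_i$. This gives a $\mb P^1$-bundle $\pi:\mf B\to\mf B_i$. Put $\partial_i=\pi^*\pi_*$. Let $c(\varpi)$ be the first Chern class of the line bundle attached to the character $-\varpi$ of $\mathbf I$, so that $c(\alpha_i)=c_1(T_\pi)$.

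These operators satisfy the nil-Hecke relations: $\partial_i^2=0$, the braid relations, and $\partial_ic(\varpi)=c(s_i\varpi)\partial_i+\langle\varpi,\alpha_i^\vee\rangle$. Hence the operators
\[
T_i=(1+c(\alpha_i))\partial_i-1
\]
satisfy the Coxeter relations of $W_a$ (cf.\ \cite{Lu}, \cite{AM}), and
\begin{equation}\label{Tc}
T_i\,c(\varpi)=c(s_i\varpi)\,T_i+\langle\varpi,\alpha_i^\vee\rangle .
\end{equation}
We write $\sigma\cdot s_i=T_i\sigma$. This defines a right action of $W_a$ for each marked point.

\begin{prop}\label{hecke}
The linear map $M^{\otimes n}\to A(\mf B)$, $[\lambda]\mapsto\sigma_\lambda$, is $W_a$-equivariant at each marked point.
\end{prop}

\begin{proof}
Let $\mc C_i\to\mf B_i$ parametrize $\epsilon$-connections whose local form at the chosen point is $\epsilon t\partial_t+A$ with $A\in\overline{\Lie\mathbf P_i}$. Then $\mb P\mc C$ is closed in $\mb P\mc C_i\times_{\mf B_i}\mf B$. Let $\pi'$ be the projection of the latter to $\mb P\mc C_i$.

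Suppose first that $p$ is special and $\alpha_i$ is short. Then $s_i$ acts trivially on $\Xi$ and $\overline{\Lie\mathbf P_i}=\overline{\Lie\mathbf I}$. As exponents are locally constant, $\mf D_\lambda$ is a union of fibers of $\pi'$. So $\pi_*\sigma_\lambda=0$, that is, $T_i\sigma_\lambda=-\sigma_\lambda$.

In all other cases $\epsilon t\partial_t+A$ induces a vector field on $\mathbf P_i/\mathbf I$. This defines a section $\zeta$ of $T_\pi\otimes\mc O(1)$ whose zero scheme is $\mb P\mc C$. At a point of $\mf D_\lambda$, its linear part is $\pm(\alpha_i(\lambda)+\delta_{i0})$. Since $\alpha_i^\vee\ne0$ in $\Xi$, this vanishes exactly when $s_i\lambda=\lambda$.

If $s_i\lambda=\lambda$, the vector field has a double zero, so its $p$-th power vanishes. It is also toral, and hence is zero. Again $\mf D_\lambda$ is a union of fibers and $T_i\sigma_\lambda=-\sigma_\lambda$.

If $s_i\lambda\ne\lambda$, there is exactly one other zero, and it is simple. After conjugating by $\mathbf I$ it is $s_i\mathbf I$, so the exponent there is $s_i\lambda$. Thus $\mf D_\lambda$ and $\mf D_{s_i\lambda}$ are the two sheets of a split \'etale double cover of their common reduced image. Let $Z\subset\mb P\mc C_i$ be the closure of that image. It has pure dimension $d$.

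The zero scheme of $\zeta$ on $\pi'^{-1}(Z)$ is a Cartier divisor, also of pure dimension $d$. Its points with $\epsilon=0$ are nonzero quasi-constant Higgs fields up to scalar. By Proposition \ref{dim} they form a substack of dimension at most $d-1$. So no component lies in $\epsilon=0$, and
\[
(c(\alpha_i)+\xi)\cap\pi'^*[Z]=[\overline{\mf D}_\lambda]+[\overline{\mf D}_{s_i\lambda}] .
\]
Write $c(\alpha_i)+\xi=(1+c(\alpha_i))-(1-\xi)$, multiply by $(1-\xi)^{-1}$, and push forward. The class $[Z]$ has zero image in $\mf B_i$, because $\dim\mf B_i=d-1$. We get $(1+c(\alpha_i))\partial_i\sigma_\lambda=\sigma_\lambda+\sigma_{s_i\lambda}$, as required.
\end{proof}

\section{Computation via the affine Weyl group}

\subsection{}
We first justify the definitions in the Introduction. The stabilizer $\Gamma\subset W_a$ of $0\in\Xi$ is generated by reflections. The alcoves in its fundamental domain give a basis of $\mathrm{sgn}\otimes_\Gamma\mb Q[W_a]$, in which the action is \eqref{M}.

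The operator $D_\varpi$ is given on a reduced word by
\[
D_\varpi(s_{i_1}\cdots s_{i_l})=\sum_j\langle\varpi,s_{i_1}\cdots s_{i_{j-1}}\alpha_{i_j}^\vee\rangle\ s_{i_1}\cdots\widehat{s_{i_j}}\cdots s_{i_l}.
\]
This is a sum over inversions, so it does not depend on the word. By \eqref{D} and induction on length, the $D_\varpi$ commute. Hence $D_f$ is defined for every polynomial $f$ in the weights, and
\begin{equation}\label{sD}
s_iD_f=D_{s_if}\,s_i+D_{\partial_if},\qquad\partial_if=(f-s_if)/\alpha_i .
\end{equation}

\begin{lemma}\label{chi}
Put $\mathbf e=|W|^{-1}\sum_{u\in W}\mathrm{sgn}(u)u$ and $\Pi=\prod_{\alpha<0}\alpha$. For $w\in W_a$, the element
\[
\chi_w=D_\Pi(\mathbf ew)
\]
lies in $\mc P$ and satisfies $[0]\chi_w=[0]w$. In particular, $[0]\mc P=M$.
\end{lemma}

\begin{proof}
Let $f$ be $W$-invariant with $f(0)=0$. Then $D_f$ commutes with $W_a$ and kills $1$, so $D_f=0$. Each $\varpi\Pi$ lies in the ideal generated by such $f$, because its degree exceeds the top degree of the coinvariant algebra. So $\chi_w\in\mc P$.

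By \eqref{sD}, $s_iD_f\mathbf e=D_{(\partial_i-s_i)f}\,\mathbf e$ for $i\ge1$. The operators $\partial_i-s_i=(1+\alpha_i)\partial_i-1$ define an action of $W$ on polynomials whose sign component consists of the ordinary invariants. Hence $\mathbf eD_\Pi\mathbf e$ is a scalar multiple of $\mathbf e$ as an operator. Applied to $1$, only the longest element contributes, and
\[
D_\Pi(\mathbf e)=|W|^{-1}\partial_{w_0}\Big(\prod_{\alpha>0}\alpha\Big)=1 .
\]
The scalar is therefore $1$. Since $[0]\mathbf e=[0]$, the lemma follows.
\end{proof}

\begin{lemma}\label{move}
For $\chi\in\mc P$, the functional $\sigma\mapsto\mathrm{ev}(\sigma\cdot\chi)$ on $A(\mf B)$ does not depend on the marked point at which $\chi$ acts.
\end{lemma}

\begin{proof}
Comparing \eqref{D} with \eqref{Tc} gives
\[
\mathrm{ev}\big((c(\varpi)\sigma)\cdot w\big)=\mathrm{ev}(\sigma\cdot D_\varpi w).
\]
So the functional kills multiples of the classes $c(\varpi)$ at the chosen point. It also kills multiples of those at the other points, since they commute with the $T_i$. By the rational Leray--Hirsch theorem for flag bundles, these classes generate $A(\mf B)$ over $A(\Bun_G)$. We may thus assume that $\sigma$ comes from $\Bun_G$.

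Compute $\mathrm{ev}$ at the trivial bundle. Each word in the $T_i$ gives an integral over a Bott--Samelson variety. Hence the value is $\deg(f_x^*\sigma\cap z)$, where $z$ is a cycle on the affine Grassmannian depending only on $\chi$, and $f_x$ modifies the trivial bundle at the point $x$. Choose a coordinate that is \'etale at both marked points in question. The maps $f_x$ then vary in a family over a connected open subset of $X$, so the degree is constant.
\end{proof}

\subsection{}
We now solve the relations obtained so far.

\begin{thm}\label{verlinde}
The elements of $\mc P$ act on $M\otimes\mb C$ by commuting normal operators with simple joint spectrum. Each joint eigenvector has $v(0)\ne0$. For every smooth pointed curve,
\[
N_g(\lambda_1,\dots,\lambda_n)=\sum_v|v(0)|^{2-2g}\prod_{j=1}^n\frac{v(\lambda_j)}{v(0)} .
\]
\end{thm}

\begin{proof}
Extend $N_g$ multilinearly to $M$. Proposition \ref{hecke}, Lemma \ref{move} and Proposition \ref{fact}(i) give
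\begin{equation}\label{fuse}
N_0([0]\chi,m,\dots)=N_0([0],m\chi,\dots)=N_0(m\chi,\dots)\qquad(\chi\in\mc P).
\end{equation}
By Lemma \ref{chi}, this reduces every genus zero number to Proposition \ref{fact}(ii). In particular these numbers do not depend on the positions of the points, and so they are symmetric.

The two-point form is nondegenerate, so \eqref{fuse} shows that $([0]\chi)\cdot m:=m\chi$ is a well-defined product on $M$. Symmetry of the three- and four-point forms makes it commutative and associative, with unit $[0]$. By Proposition \ref{fact}(iii), $N_g(\lambda)$ is the coefficient of $[0]$ in
\[
[\lambda_1]\cdots[\lambda_n]\,\Omega^g,\qquad\Omega=\sum_{\mu\in\Xi}[\mu][\mu^*].
\]

The equality $N_0(\lambda,\mu,\nu^*)=N_0(\lambda^*,\nu,\mu^*)$ says that multiplication by $[\lambda^*]$ is adjoint to multiplication by $[\lambda]$. So there is an orthonormal joint eigenbasis. If $[\lambda^*]$ acts on $v$ by $b_\lambda$, adjointness gives $v(\lambda)=b_\lambda v(0)$. Hence $v(0)\ne0$, the eigenvalues determine $v$ up to scalar, and $\Omega$ acts on $v$ by $\sum_\mu|b_\mu|^2=|v(0)|^{-2}$. Expanding $[0]$ in this basis gives the stated expression for $N_g(\lambda^*)=N_g(\lambda)$.
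\end{proof}

\subsection{}
Finally, we return from $\bar{\mf g}$-connections to ordinary connections.

\begin{thm}[= Theorem A]\label{main}
Let $X$ be a smooth projective curve of genus $g>1$. Then $\deg(\Ver^G_{X/k})$ equals $Z_g(G,p)$ if $p$ is not special, and $Z_g(G,p)Z_g(G^*,p)$ if $p$ is special.
\end{thm}

\begin{proof}
Let $\mf D_G$ be the stack of dormant $\bar{\mf g}$-connections without marked points. It is smooth, and $\mf D_G\to\Bun_G(X)$ has degree $Z_g(G,p)$ by Theorem \ref{verlinde}. If $p$ is not special, this map is $\Ver^G_{X/k}$.

Let $p$ be special. Then $\Ver^G_{X/k}$ factors through $\mf D_G$. For a $G^*$-bundle $E^*$, put $E=\tau^*_*E^*$. The image of the Atiyah algebra of $E^*$ in that of $E$ is a restricted subalgebra, and is an extension of $T_X$ by $\mf n_E$. So it is a dormant $\bar{\mf g}$-connection on $E$. Its lifts to dormant $\mf g$-connections are exactly the dormant $\overline{\Lie G^*}$-connections on $E^*$. We obtain a cartesian square
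\[
\begin{array}{ccc}
\mf D_{G^*}&\longrightarrow&\Bun_G(X^{(1)})\\
\downarrow&&\downarrow\\
\Bun_{G^*}(X)&\stackrel{j}{\longrightarrow}&\mf D_G .
\end{array}
\]

We claim that $j$ is surjective. A point of $\mf D_G$ is a $G$-invariant foliation $\mc F$ on a bundle $E$, extending $T_X$ by $\mf n$. It induces a dormant connection on $\tau_*E$. Its Cartier descent $E_1=E/\mc F$ is a $G^*$-bundle on $X^{(1)}$, so $E_1=(E^*)^{(1)}$ for a $G^*$-bundle $E^*$ on $X$. The Frobenius of $E$ factors as $E\to E_1\to E^{(1)}$. Untwisting the second arrow gives a $\tau^*$-equivariant map $E^*\to E$ whose composite with $E\to E_1$ is Frobenius. The image of its differential therefore lies in $\mc F$, and equals $\mc F$ by rank. This proves the claim.

Hence $\mf D_G$ is irreducible and $j$ is dominant. The right vertical arrow thus has the same degree as the left one, namely $Z_g(G^*,p)$. Degrees multiply under composition, and the theorem follows.
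\end{proof}

Write $-\alpha_0^\vee=\sum_{i\geq1} n_i\alpha_i^\vee$ and $n_0=1$. Then $\sum_in_i(1+s_i)$ lies in $\mc P$. Up to the signs of the basis vectors, it acts as the Laplacian of the graph on $\Xi$ in which $\lambda$ and $s_i\lambda\ne\lambda$ are joined by an edge of weight $n_i$. When this graph is a path, the Laplacian has simple spectrum and determines $Z_g$ by itself.

\begin{cor}
For every curve of genus $g>1$, the degree of $\Ver^G_{X/k}$ is as follows.
\[
\renewcommand{\arraystretch}{1.5}
\begin{array}{l|l}
(G,p)&\deg(\Ver^G_{X/k})\\ \hline
(\mathrm{SL}_2,p)&p^{g-1}+(p/2)^{g-1}\sum_{j=1}^{p-1}\sin^{2-2g}(\pi j/2p)\\
(\mathrm{Sp}_4,2)&4^g\\
(G_2,2)&b_g:=2\cdot4^{g-1}+(20+8\sqrt5)^{g-1}+(20-8\sqrt5)^{g-1}\\
(\mathrm{Sp}_6,2),\ (\mathrm{Spin}_7,2)&2^g\,b_g\\
(G_2,3)&\big(3^{g-1}+(12+6\sqrt3)^{g-1}+(12-6\sqrt3)^{g-1}\big)^2\\
(F_4,2)&\big(4^{g-1}+\sum_x(x^2-6x+6)^{2g-2}\big)^2
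\end{array}
\]
In the last line, $x$ runs through the roots of $x^3-12x^2+36x-24$.
\end{cor}

\begin{proof}
Each graph is a path starting at $0$. The successive edge weights are $(1,\dots,1)$, with $p$ vertices, for $\mathrm{SL}_2$; $(1)$ for $(\mathrm{Sp}_{2n},2)$; $(1,2,1)$ for $(G_2,2)$ and $(\mathrm{Spin}_7,2)$; $(1,2)$ for $(G_2,3)$; and $(1,2,3)$ for $(F_4,2)$.

In the first case the eigenvectors are $m\mapsto\cos((2m+1)\pi j/2p)$ for $0\le j<p$. The path $(1,2,1)$ splits into two $2\times2$ blocks under its reflection. For the weights $(1,\dots,n-1)$, the eigenvectors are given by Laguerre polynomials, as $(L_0(x),\dots,L_{n-1}(x))$ with $L_n(x)=L_{n-1}(x)$. Normalizing these vectors and applying Theorem \ref{main} gives the table.
\end{proof}

In particular, if $U$ denotes the right-hand side of \eqref{HW}, then the exact degree for $\mathrm{SL}_2$ is $p^{g-1}+2^{-g}(U-p^{g-1})$ on every curve and for every $p$. This agrees with \cite{Zh} for general curves and odd $p$.

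\end{document}
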